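\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Walk}{\mathrm{Walk}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}

\begin{document}
\title{Short Tours for Convex Neighborhoods:\\ the Approximation Threshold is $(\log n)^{1/3\pm o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The traveling salesman problem with neighborhoods asks for a shortest tour that meets each of $n$ given regions. For connected regions in the plane, an $O(\log n)$-approximation has been known since 1995. A long-standing question is whether a constant ratio can be achieved, at least for convex regions.

In this paper we answer the question for convex regions, and determine the best possible ratio up to powers of $\log\log n$. We give a deterministic polynomial-time $O((\log n\log\log n)^{1/3})$-approximation for arbitrary convex polygons. We then prove that no constant ratio is possible unless $\mathrm P=\mathrm{NP}$, and that under the Exponential Time Hypothesis the ratio must be $\Omega((\log n)^{1/3}/(\log\log n)^4)$. The lower bounds hold even for fat polygons. The algorithm also yields an $O(\log\log n)$-approximation for arbitrary line segments.
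\end{abstract}

\section{Introduction}

Given $n$ regions in the plane, the \emph{traveling salesman problem with neighborhoods} (TSPN) is to find a shortest closed curve that meets all of them \cite{AH94}. Mata and Mitchell \cite{MM95} gave an $O(\log n)$-approximation for connected polygonal regions. Constant ratios are known under further restrictions. These include regions of comparable diameter \cite{DM03}, disjoint regions \cite{BGK05,Mit10}, and disks \cite{DT17}. In the other direction, the problem is APX-hard for segments \cite{EFS09}, and NP-hard to approximate below $2$ for connected regions \cite{SS06}.

Whether arbitrary convex regions admit a constant ratio is a basic open question in this area \cite{DT16}.\footnote{An extension of the method of \cite{Mit10} to overlapping convex regions was announced in that paper. We know of no published proof, and later work treats the case as open. By Theorem \ref{thm:hard}, a constant ratio would imply $\mathrm P=\mathrm{NP}$.} To our knowledge, the best published ratio for convex regions, and even for segments, is still $O(\log n)$; see \cite{AKLV22,GhS25} for recent accounts. In this paper we show that the correct ratio for convex polygons is $(\log n)^{1/3}$, up to powers of $\log\log n$.

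Our starting point is the work of Gottlieb and Solomon \cite{GS14} on light spanners. They bound the sum of the radii in a net hierarchy by distributing it as a load along a path. Each level contributes a constant load, so the total is logarithmic unless the geometry makes the loads summable, as snowflaking does. They also show that a path with relative excess length $\eps$ has relative sideways motion $O(\sqrt\eps)$ \cite[Lemma 2.3]{GS14}. The logarithm in TSPN is the same sum of radii, and these two ideas together determine how much of it convexity can save.

The algorithm is presented in Section \ref{sec:alg}. We build a short curve that passes near every region, and charge all further costs to it. Regions that approach the curve three times while turning by at most $\tau$ can be visited with a load of $O(\tau)$ per level. Regions that follow the curve through a turn of $B$ force the curve itself to bend, and these loads sum to $O(1/B)$ over all levels. Every other region behaves like a polygon with about $B/\tau$ sides, and is handled by rounding a linear program. Balancing $\tau\log n$, $1/B$ and $B/\tau$ gives Theorem \ref{thm:alg}.

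The lower bound is presented in Section \ref{sec:hard}. We construct a flat snowflake-like curve on which all three estimates are tight at once, and encode hypergraph vertex cover above it at many scales. This gives Theorem \ref{thm:hard}. Hypergraph vertex cover was used for TSPN in \cite{SS06}, and short detours from a fixed curve encode vertex cover in \cite{EFS09,AKLV22}. Curves with small bends at many scales appear in \cite{Jon90,AA93}. The new ingredient is a curve in which a single bend is shared by many scales.

The rest of this section fixes notation. Consequences of the two theorems are collected in Section \ref{sec:apps}.

\subsection{Preliminaries}

\paragraph{Regions and networks.}
A \emph{region} is a closed convex polygon with rational vertices, possibly a segment or a point. We write $d_K$ for the diameter of region $K$, and $\OPT$ for the optimal tour length. A \emph{network} is a connected finite union of segments. Doubling a network gives a tour, so it suffices to find a short network that meets every region. Logarithms are in base $2$, and $H=\lceil\log n\rceil+2$.

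\paragraph{Floors and spikes.}
A \emph{floor} of width $\Lambda$ is a piecewise linear $1$-Lipschitz function $f:[0,\Lambda]\to\mathbb R$, which we identify with its graph. The \emph{height} of a point $z=(x,y)$ is $h(z)=y-f(x)$. A \emph{spike} at $x$ is a vertical segment going up from $(x,f(x))$.

\paragraph{Hierarchical nets.}
A \emph{net-point} of $f$ is a pair $(q,r)$, where the \emph{radius} $r\in[1,\Lambda]$ is a power of two and $q\in r\mathbb Z\cap[0,\Lambda]$. If $\Lambda\le 2n$, the radii of all net-points sum to $O(H\Lambda)$. The net-point \emph{$\lambda$-reaches} a point $z=(x,y)$ above $f$ if $|x-q|+h(z)\le\lambda r$. In that case $z$ is within $\ell_\infty$ distance $\lambda r$ of $(q,f(q))$.

The \emph{box} of $(q,r)$ is the axis-parallel square of side $14r$ centered at $(q,f(q))$. To \emph{buy} the net-point is to add to the network a grid of mesh $r/100$ filling its box. This costs $O(r)$, and the grid is attached to $f$.

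\begin{fact}\label{fact:buy}
The grid of $(q,r)$ meets every region $K$ that meets its box and has $d_K\ge r/50$.
\end{fact}

\section{Approximation via Lipschitz graphs}\label{sec:alg}

We first record a property of Lipschitz functions (Section \ref{sec:lip}), and reduce TSPN to a covering problem above a floor (Section \ref{sec:red}). We then round this problem for regions with few sides (Section \ref{sec:few}), and show that all other regions can be visited cheaply (Section \ref{sec:many}).

\subsection{Properties of Lipschitz functions}\label{sec:lip}

Let $f$ be $1$-Lipschitz on an interval $I_0$, and consider the tree of intervals obtained by repeatedly halving $I_0$. Let $m_I$ be the slope of the chord of $f$ over $I$, and let $\beta(I)|I|$ be the largest vertical distance between $f$ and this chord.

Fix $\theta\in(0,1]$. We choose \emph{leaders} from the top down. The root is a leader, and $I$ is a leader if $m_I$ differs by more than $\theta$ from the slope of the smallest leader strictly containing $I$. The \emph{leader of} $I$ is the smallest leader containing $I$. Two intervals with the same leader have slopes within $2\theta$.

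The next lemma is a multiscale form of the quadratic relation between bending and excess length. The first bound is due to Jones \cite{Jon90}, and the second is a standard stopping-time estimate \cite{DS91}.

\begin{lemma}\label{lem:sum}
$\sum_I\beta(I)^2|I|=O(|I_0|)$, and the leaders have total length $O(|I_0|/\theta^2)$.
\end{lemma}

\begin{proof}
For any partition of $I$ into intervals $J$,
\[
\sum_J|J|(m_J-m_I)^2=\sum_J|J|m_J^2-|I|m_I^2 .
\]
These quantities telescope under successive refinements, and so sum to at most $|I_0|$. Truncate the tree at any depth, and partition each leader into the maximal leaders below it and the remaining leaves. This gives the second bound.

Let $\Delta(I)=|m_J-m_I|$, where $J$ is either half of $I$. The same identity gives $\sum_I\Delta(I)^2|I|\le|I_0|$. Adding up midpoint displacements, $\beta(I)\le\sum_{i\ge0}2^{-i}\max_J\Delta(J)$, where $J$ ranges over the descendants of $I$ of length $2^{-i}|I|$. By Cauchy--Schwarz,
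\[
\beta(I)^2|I|\le O(1)\sum_{i\ge0}2^{-i/2}\sum_J\Delta(J)^2|J|.
\]
Summing over $I$ gives the first bound.
\end{proof}

\subsection{Reduction to floors}\label{sec:red}

Call a face \emph{Lipschitz} if, after a rotation by a multiple of $45^\circ$, it is the area between two piecewise linear $1$-Lipschitz graphs with common endpoints. The following is an elementary, constructive analogue of a decomposition of Jones \cite{Jon90}.

\begin{lemma}\label{lem:faces}
Let $G$ be a connected subgraph of the unit grid in $Q=[0,n]^2$ that contains $\partial Q$. In polynomial time, $G$ can be extended to a network of length $O(|G|)$ whose bounded faces are all Lipschitz.
\end{lemma}

\begin{proof}
Add the sides of all grid squares of $Q$ that touch $G$. The bounded faces are now simple rectilinear polygons.

We first cut each face into histograms, as in \cite{Lev86}. Take an edge as the \emph{base}, and remove the part of the face that is visible from the base in the perpendicular direction. Each remaining component is cut off by one segment, and we recurse on it with that segment as its base. A base is as long as the part of the original boundary that it sees, and no part is seen twice. The total length therefore grows by a constant factor.

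Write a histogram as $\{0<x<a,\ b(x)<y<0\}$. Here $b$ is an integer step function that takes the larger value at each jump, with $b(0)=b(a)=0$. Let $f(x)=\max_u(b(u)-|x-u|)$. The area between $f$ and the base is a Lipschitz face. On each component of $\{f>b\}$, the function $f$ has slope $-1$ and then slope $+1$, where either part may be empty. Separate the two parts by a vertical cut from $f$ down to $b$.

Consider a part $(u,v)$ of slope $-1$; the other case is symmetric. Let $\psi(x)=\sup_{x<x'<v}b(x')$. The area between $\psi$ and $f$ is bounded by two chains that run down and to the right, so it is a Lipschitz face after a rotation by $45^\circ$. The lower chain starts at $(u,f(u))$. Its vertical segments lie on the boundary of the histogram, and their total length is at least $v-u$ plus the length of the cut. We charge to them the cut and the parts of $f$ and $\psi$ over $(u,v)$.

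The area between $b$ and $\psi$ consists of smaller integer histograms. Their vertical sides are uncharged parts of the vertical sides of the original histogram. We recurse on them, so each vertical side carries a constant load in total.
\end{proof}

\paragraph{The skeleton.}
Find by linear programming a smallest axis-parallel square $Q$ that meets all regions. If it is a point we are done, and otherwise we scale it to $[0,n]^2$. Every feasible tour then has diameter at least $n$. We include $\partial Q$ in the network, and keep only the regions in the interior of $Q$.

Next comes a standard greedy selection. Fix a point $p_K\in K$ in each region, and scan the regions by nondecreasing diameter. Select $K$ if the disk of radius $2d_K$ about $p_K$ misses the disks selected earlier. If two or more disks are selected, an optimal tour has length at least $d_K$ in each. Hence the selected points have a spanning tree of length $O(\OPT)$.

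Round a minimum spanning tree of these points to the grid, route its edges along the grid, join it to $\partial Q$, and apply Lemma \ref{lem:faces}. We obtain a network $\Gamma$ of length $O(\OPT)$ that passes within $4d_K+1$ of each region $K$. Regions within distance $2$ of $\Gamma$ are joined to it directly, at total cost at most $2n$.

Every remaining region $K$ lies inside a face of $\Gamma$ and has $d_K>1/4$. We regard each face as having two floors, its lower boundary and its upper boundary turned upside down. The widths of all floors sum to $O(\OPT)$. Each point of $K$ has height between $2$ and the width $\Lambda$ above both floors. It is also within $5d_K+1\le9d_K$ of $\Gamma$, so the smaller of its two heights is at most $13d_K$.

\paragraph{Profiles.}
Fix a floor $f$ of the face containing $K$. The \emph{profile} of $K$ is the part of its lower boundary with slopes in $[-2,2]$, or its lowest vertex if there is no such edge. It is the graph of a convex function $g$, and we call $c=g-f$ the \emph{clearance}. Outside the profile, the lower boundary rises at rate more than $2$. So for $z=(x,y)\in K$, the point $x^*$ of the domain of $g$ nearest to $x$ satisfies $c(x^*)+|x-x^*|\le h(z)$. A net-point that $3$-reaches a point of $K$ therefore $3$-reaches a point of the profile.

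\paragraph{The linear program.}
A net-point $(q,r)$ of either floor of the face \emph{serves} $K$ if $r\le13d_K$ and it $3$-reaches a point of the profile. We minimize $\sum r\mu_{(q,r)}$ over $\mu\ge0$, subject to each remaining region being served by net-points of total mass at least $1$.

\begin{lemma}\label{lem:lp}
The value of this program is $O(\OPT)$.
\end{lemma}

\begin{proof}
For each $K$, take a point $z=(x,y)\in K$ on an optimal tour, and the floor above which $z$ has smaller height. The net-point with $r\le h(z)<2r$ and $q\le x<q+r$ serves $K$. Give it mass $1$.

For each net-point so chosen keep one such $z$, and draw the disk of radius $r/4$ about it. The disk lies in the face. Its points have height in $[r/2,3r]$ and abscissa within $2r$ of $q$. Hence each point of the plane lies in $O(1)$ disks. The tour has diameter at least $n$, so it leaves each disk, and has length at least $r/4$ inside it.
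\end{proof}

Fix an optimal $\mu$, and assign each region to a floor that serves it with mass at least $1/2$. From now on we consider one floor $f$, of width $\Lambda\le2n$, and the regions assigned to it. Let $\nu$ be the part of the objective contributed by $f$.

\subsection{Regions with few sides}\label{sec:few}

Consider an interval $J$ between two vertices of a profile. Call $J$ \emph{simple} if the chord of $g$ over $J$ has height at most $2c(x)$ at every $x\in J$. A single edge is simple. We choose \emph{pivots} from left to right. The first vertex is a pivot. From each pivot we advance one vertex at a time, and place the next pivot at the last vertex, or as soon as one more edge would make the interval non-simple.

The chords between consecutive pivots are the \emph{sides} of $K$. They lie in $K$ by convexity. A one-point profile counts as one side. Every net-point that serves $K$ $6$-reaches a point on some side.

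The next proof oversamples and then repairs the rare failures, as is done for $\eps$-nets in \cite{AES10}.

\begin{lemma}\label{lem:round}
All regions with at most $k$ sides can be met at cost $O(\Lambda+k\nu\log H)$.
\end{lemma}

\begin{proof}
Let $\eta=H^{-2}$. A side over $[u,v]$ is \emph{grazing} if its height at some $x$ is at most $\eta\min(x-u,v-x)$. We first meet all grazing sides. Such a side spans a dyadic interval $I$ with $|I|\ge1$, over which its minimum height is at most $2\eta|I|$.

For each dyadic $I\subseteq[0,\Lambda]$ with $|I|\ge1$ and each $\phi\in H^{-1}\mathbb Z$, let $x_\phi$ maximize $f(x)-\phi x$ on $I$. Note that $x_\phi$ is nonincreasing in $\phi$. For $|\phi|\le2$, erect at $x_\phi$ a spike of length
\[
2\eta|I|+(x_\phi-x_{\phi+1/H})/H .
\]
These spikes cost $O(|I|/H)$ for each $I$, and $O(\Lambda)$ overall. A side with slope in $[\phi,\phi+1/H)$ attains its minimum height over $I$ at some $x'\in[x_{\phi+1/H},x_\phi]$. Since $f(x_\phi)\ge f(x')+\phi(x_\phi-x')$, its height at $x_\phi$ exceeds this minimum by at most $(x_\phi-x')/H$. So every grazing side is met.

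Now let $K$ have no grazing side, and cut each side at its midpoint. There is a half $\sigma_K$, and a set $S_K$ of net-points serving $K$, such that $\mu(S_K)\ge1/(4k)$ and each member of $S_K$ $6$-reaches a point of $\sigma_K$. Let $z_K$ be the end of $\sigma_K$ that is an end of the side, and let $h_K=h(z_K)$. The point of $\sigma_K$ at horizontal distance $t$ from $z_K$ has height at least
\begin{equation}\label{eq:wedge}
\max(\eta t,\ h_K-3t)\ge\eta(h_K+t)/5 .
\end{equation}
The \emph{home} of $K$ is the net-point $(q_K,r_K)$ such that $r_K\le h_K<2r_K$ and $z_K$ lies over $[q_K,q_K+r_K)$. Since $K$ is served, it has a point of height at most $39d_K$, and so $h_K\le41d_K$. By Fact \ref{fact:buy}, buying its home meets $K$.

Let $\eps$ be a sufficiently small constant times $\eta$. Partition the regions into classes whose members agree in the following data:
\begin{itemize}\itemsep0pt
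\item the home, and the position of $z_K$ up to $\eps r_K$;
\item the direction of $\sigma_K$ (left or right), and its slope up to $\eps$;
\item $r_K$ plus the horizontal length of $\sigma_K$, up to a factor $1+\eps$;
\item $d_K$, up to a factor $2$.
\end{itemize}
There are $H^{O(1)}$ classes per home. Let $K$ and $K'$ be in one class, and let $(q,r)\in S_K$ $6$-reach the point of $\sigma_K$ at horizontal distance $t$. That point is within $O(\eps)(h_K+t)$ of $\sigma_{K'}$, and by (\ref{eq:wedge}) this distance is at most $r$. Also $r\le26d_{K'}$.So buying any member of $S_K$ meets the entire class.

Buy each net-point independently with probability $\min(1,Ck\mu_{(q,r)}\ln H)$. In each class fix one region $K$, and if no member of $S_K$ was bought, buy the home. This happens with probability at most $H^{-C/4}$. For a large constant $C$, the homes cost $H^{-C/4}\cdot H^{O(1)}\cdot O(H\Lambda)=O(\Lambda)$ in expectation. The expected total cost is an explicit sum of polynomially many products, so the method of conditional expectations makes the choice deterministic.
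\end{proof}

\subsection{Regions with many sides}\label{sec:many}

Suppose that $K$ has $k$ sides. Extending every other side by one edge of the profile gives at least $(k-1)/2$ non-simple intervals with disjoint interiors. In each such interval $J$, fix a point $x$ at which the chord exceeds $g$ by more than $c(x)$. We call $x$ a \emph{contact}, and associate with it:
\begin{itemize}\itemsep0pt
\item the distance $s$ from $x$ to the nearer end of $J$;
\item the slope $\phi$ of $g$ just to the right of $x$;
\item the \emph{range}, which is the smallest interval containing the slopes of $g$ on $J$, and its length $t$.
\end{itemize}
The chord exceeds $g(x)$ by at most $ts$, so
\begin{equation}\label{eq:contact}
2<c(x)<ts .
\end{equation}
By convexity, the ranges of the contacts have disjoint interiors and occur in increasing order.

\begin{lemma}\label{lem:straight}
For $\tau\in(0,1]$, spikes of total length $O(\tau H\Lambda)$ meet every region that has three contacts whose ranges lie in an interval of length $\tau$.
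\end{lemma}

\begin{proof}
Let the contacts be $x_1<x_2<x_3$. We treat the regions with $d:=x_2-x_1\le x_3-x_2$; the others are symmetric. Put $a=x_1$, $b=x_2$ and $w=s_1/4$. Then $w\le d/4$, and (\ref{eq:contact}) gives $c(a)\le4\tau w$ and $c(b)\le\tau d$. The slope of $g$ varies by at most $\tau$ on $[a-w,a+2d]$.

Split the regions into $O(H)$ groups, within which the values of $d$ agree up to a factor $5/4$. Scan each group by nonincreasing $w$. Select a region if its \emph{window} $[a-w,a]$ misses the windows selected earlier in the group, and then erect a spike of length $15\tau w$ at $a$. Spreading each spike over its window, a group puts a load of at most $15\tau$ on each point. This gives the cost bound.

Consider an unselected region, and mark its data with tildes. Its window meets a selected window with $w\ge\tilde w$, so $a-w\le\tilde a\le a+\tilde w$. Therefore $a,\tilde a,b,\tilde b$ all lie in both $[a-w,a+2d]$ and $[\tilde a-\tilde w,\tilde a+2\tilde d]$. Moreover $b-\tilde a\ge3d/4$ and $\tilde b-a\ge d/2$.

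On the intersection of these two intervals let $e=\tilde g-g=\tilde c-c$. Its slope varies by at most $2\tau$. As clearances are positive,
\[
e(\tilde a)\le4\tau w\le\tau d,\qquad e(b)\ge-\tau d,\qquad e(a)\ge-\tau d,\qquad e(\tilde b)\le5\tau d/4 .
\]
The mean slope of $e$ is thus at least $-3\tau$ on $[\tilde a,b]$, and at most $5\tau$ on $[a,\tilde b]$. So all its slopes have absolute value at most $7\tau$. It follows that
\[
\tilde c(a)=c(a)+e(a)\le4\tau w+e(\tilde a)+7\tau w\le15\tau w,
\]
and the spike at $a$ meets the unselected region.
\end{proof}

\begin{lemma}\label{lem:bent}
For $\theta\in(0,1]$, spikes of total length $O(\Lambda/\theta)$ meet every region that has two contacts with $t_1,t_2\le\theta$ and $50\theta\le\phi_2-\phi_1\le100\theta$.
\end{lemma}

\begin{proof}
We use the familiar one-third shift of dyadic grids. Extend $f$ by constants, and let $\Lambda'\in[3\Lambda,6\Lambda)$ be a power of two. Consider the three trees with roots $[0,\Lambda']-j\Lambda'/3$, for $j=0,1,2$, down to intervals of length $1$.

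Call $I$ \emph{active} if it is a leader or if $\beta(I)>\theta$. At each end of an active $I$ that lies in $[0,\Lambda]$, erect a spike of length $(123\theta+7\beta(I))|I|$. By Lemma \ref{lem:sum}, the total length is
\[
O\Big(\theta\sum_{I\text{ leader}}|I|+\frac1\theta\sum_I\beta(I)^2|I|\Big)=O(\Lambda/\theta).
\]

Consider two contacts $x_1<x_2$ as in the statement. For each length $\lambda$, the endpoints of the intervals of that length in the three trees interleave with spacing $\lambda/3$. So a point is closer than $\lambda/6$ to an endpoint in at most one tree. Hence some tree has intervals $I_1\ni x_1$ and $I_2\ni x_2$ such that $s_i/2<|I_i|\le s_i$ and $x_i$ is at least $|I_i|/6$ from both ends of $I_i$.

Let $u$ be an end of $I_i$. Using $c(x_i)\le2\theta|I_i|$,
\[
m_{I_i}(u-x_i)-\beta(I_i)|I_i|\ \le\ f(u)-f(x_i)\ \le\ g(u)-f(x_i)\ \le\ \phi_i(u-x_i)+\theta|u-x_i|+2\theta|I_i| .
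\]
The two ends together give
\begin{equation}\label{eq:slope}
|m_{I_i}-\phi_i|\le13\theta+6\beta(I_i).
\end{equation}

The intervals $I_1$ and $I_2$ have disjoint interiors. Follow the two tree paths from them up to, but excluding, their lowest common ancestor. Suppose no interval on these paths is active. Then $I_1$ and $I_2$ have the same leader, and (\ref{eq:slope}) gives $\phi_2-\phi_1\le40\theta$, a contradiction.

By symmetry, let $I$ be the lowest active interval on the path from $I_1$. Either $I=I_1$, or $I_1$ is inactive and has the same leader as $I$. In both cases $|m_I-\phi_1|\le21\theta+6\beta(I)$. The right end $u$ of $I$ lies in $[x_1,x_2]$, where the slope of $g$ is at most $\phi_2$. Therefore
\[
c(u)\le c(x_1)+(\phi_2-m_I)(u-x_1)+\beta(I)|I|\le(123\theta+7\beta(I))|I|,
\]
and the spike at $u$ meets the region.
\end{proof}

Fix $0<\tau\le B\le1$. Apply Lemma \ref{lem:straight} with $\tau$, and Lemma \ref{lem:bent} with every $\theta\in\{B,2B,4B,\ldots\}$ up to $1$. The cost is $O((\tau H+1/B)\Lambda)$.

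\begin{lemma}\label{lem:count}
A region that is missed by these spikes has $O(B/\tau+\log(2/B))$ sides.
\end{lemma}

\begin{proof}
For each listed $\theta$, any two contacts with $t\le\theta$ have slopes less than $50\theta$ apart. Otherwise Lemma \ref{lem:bent} would apply with $\theta$ or a larger listed value, since slopes differ by at most $4$. The ranges of all these contacts therefore lie in an interval of length $52\theta$.

In particular, $O(1)$ contacts have $t\in(\theta/2,\theta]$. At most $8$ have $t>1/2$. So $O(\log(2/B))$ contacts have $t>B$. Group the other contacts into consecutive triples. By Lemma \ref{lem:straight}, the ranges of each triple span more than $\tau$, so there are at most $52B/\tau$ triples.
\end{proof}

We meet the remaining regions by Lemma \ref{lem:round}, and sum over all floors. Both $\sum\Lambda$ and $\sum\nu$ are $O(\OPT)$, so the ratio is
\[
O\big(\tau H+1/B+(B/\tau+\log(2/B))\log H\big).
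\]
Take $B=1/\rho$ and $\tau=\rho/H$, where $\rho=\lfloor(H\log H)^{1/3}\rfloor$. All steps take polynomial time, and we conclude:

\begin{theorem}\label{thm:alg}
TSPN for $n$ convex polygons in the plane has a deterministic polynomial-time approximation algorithm with ratio $O((\log n\log\log n)^{1/3})$.
\end{theorem}

\section{Hardness via snowflake curves}\label{sec:hard}

In this section we show that the exponent $1/3$ cannot be improved. After some intuition (Section \ref{sec:int}), the proof has two stages.
\begin{enumerate}\itemsep0pt
\item The first stage (Section \ref{sec:s1}) turns a formula into a hypergraph, and the hypergraph into convex polygons above a floor. A small vertex cover gives a short tour.
\item The second stage (Section \ref{sec:s2}) bounds the load that each part of a tour can put on the floor. If all vertex covers are large, then every tour is long.
\end{enumerate}

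\subsection{Intuition and High-Level Ideas}\label{sec:int}

We ignore logarithmic factors here. Consider a hypergraph with edges of size $R$, for which it is hard to tell whether a cover needs a $1/R$ fraction or a constant fraction of the vertices. Place many copies of its vertices, evenly spaced, just above a curve of unit length. Represent an edge by the convex hull of copies of its vertices.

Suppose that the hulls leave the curve at angle $\tau$, and that the copies are at height $\tau$ times their spacing. A longer spike then does the work of only proportionally more short ones. So meeting the hulls costs $\tau/R$ in the one case and $\tau$ in the other. With $H$ such levels at different scales, and $\tau=R/H$, the totals are $1$ and $R$.

For $R$ copies to be in convex position, the curve must bend by an angle $B=R\tau$. Such a bend increases the length by a factor $1+B^2$, so only $1/B^2$ scales can be bent in this way. Giving each level its own bend forces $H=R^4$. We will instead arrange that each bend serves $R$ levels on average. Then $H=R/B^2$, that is, $H=R^3$.

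\subsection{Stage I}\label{sec:s1}

\paragraph{The hypergraph.}
We use the PCP theorem \cite{ALMSS98} with parallel repetition \cite{Raz98}, in the regular form of \cite{Fei98}. That form has a biregular constraint graph. Replicating the variables so that the two sides have equal size makes it regular and preserves the optimum.

\begin{theorem}\label{thm:pcp}
For $\xi\in(0,1/2)$, a 3SAT formula of size $N$ can be transformed in time $N^{O(\log(1/\xi))}$ into a system of binary constraints on a regular graph, over an alphabet $\Sigma$ of size $\xi^{-O(1)}$. If the formula is satisfiable, so is the system. Otherwise every assignment satisfies at most a $\xi$ fraction of the constraints.
\end{theorem}

For constant edge size, a sharper form of the next lemma is known \cite{DGKR05}. We need large edges together with few vertices, and obtain them from a random list-recoverable code.

\begin{lemma}\label{lem:hyper}
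For an integer $\kappa\ge2$, a 3SAT formula of size $N$ can be transformed in time $N^{O(\log\kappa)}2^{\kappa^{O(1)}}$ into a hypergraph with $m=N^{O(\log\kappa)}$ vertices and edges of size $O(\kappa\log\kappa)$. If the formula is satisfiable, there is a vertex cover of size $m/\kappa$. Otherwise every vertex cover has size greater than $m/8$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:pcp} with $\xi=1/(20\kappa^2)$. We may assume that each constraint allows some pair of values. Let $t=\lceil2\log|\Sigma|\rceil$ and $U=[t]\times[\kappa]$. For $a\in\Sigma$, let $C(a)\subset U$ contain one independent uniform element from each of the $t$ rows.

If $A\subset U$ has $|A|\le|U|/2$, then $C(a)\subseteq A$ with probability at most $2^{-t}$, by the AM--GM inequality. So the probability that some such $A$ contains $C(a)$ for $3\kappa$ values of $a$ is at most $2^{t\kappa}(|\Sigma|2^{-t})^{3\kappa}<1$. Find by exhaustive search a choice for which this does not happen.

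The vertices are the pairs $(x,u)$, with $x$ a variable and $u\in U$. For a constraint on $x,x'$, a subset of $\{x,x'\}\times U$ is an edge if it meets $(\{x\}\times C(a))\cup(\{x'\}\times C(a'))$ for every allowed pair $(a,a')$. A satisfying assignment gives a cover of size $m/\kappa$.

Let $Y$ be a cover of size at most $m/8$, and give $x$ the list $\{a:\{x\}\times C(a)\subseteq Y\}$. For each constraint, $(\{x,x'\}\times U)\setminus Y$ is not an edge, so the two lists contain an allowed pair. At least $3/4$ of the variables have at most $|U|/2$ vertices in $Y$, and hence lists shorter than $3\kappa$. By regularity, at least half of the constraints join two such variables. A random choice from the lists satisfies an expected fraction at least $1/(18\kappa^2)>\xi$, so the formula is satisfiable.
\end{proof}

Let $R=2^D=\Theta(\kappa\log\kappa)$ be at least twice the largest edge size, with $D\ge3$.

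\paragraph{A random walk of slopes.}
Let $a_0=1/(2R)$ and $a_{k+1}=\frac12(1-\frac1D)a_k$. Then
\begin{equation}\label{eq:ak}
a_k\ge2^{-k}/(8R)\qquad(0\le k\le D).
\end{equation}
We define a recursive procedure that changes a current slope. The call $\Walk(D)$ is a single step, a \emph{mark}, which leaves the slope unchanged. For $k<D$, a call $\Walk(k)$ begun at slope $s$ does the following.
\begin{enumerate}\itemsep0pt
\item \emph{Open at depth $k$:} choose $\sigma=\pm1$ uniformly, and jump to $s+\sigma a_k$.
\item Call $\Walk(k+1)$.
\item \emph{Close:} jump to $s$ or to $s+2\sigma a_k$, with the probabilities that preserve the expected slope. In the first case go back to 1, and in the second case return.
\end{enumerate}
By induction, $\Walk(k)$ stays in $[s-2a_k,s+2a_k]$, and returns at a uniformly random end of this interval. All jump probabilities are $\frac12$, $\frac1{2D}$ or $1-\frac1{2D}$. Since $a_k-2a_{k+1}=a_k/D$, we have:

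\begin{observation}\label{ob:gap}
Every slope $s'$ that can occur during the call in line 2 satisfies $\sigma(s'-s)\ge a_k/D$.
\end{observation}

By symmetry, the end at which a call returns is independent of its number of marks. So each iteration of $\Walk(k)$ is the last with probability $1/2$, independently of its number of marks. A geometric sum of independent, identically distributed geometric variables is geometric, which gives the first part of the next observation.

\begin{observation}\label{ob:marks}
The number of marks in $\Walk(k)$ is geometric with mean $2^{D-k}$. At any moment of a call $\Walk(k+1)$, given the past, the expected number of marks remaining in that call is less than $2^{D-k}$.
\end{observation}

For the second part, the iterations not yet begun in the active call at depth $k'$ contribute at most as much as a fresh call, and $\sum_{k<k'\le D}2^{D-k'}<2^{D-k}$.

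The full process starts at slope $0$ and calls $\Walk(0)$ repeatedly. It halts when a call returns at slope $\pm1$, or when $R^3/8$ marks have been made. A \emph{step} is a jump or a mark. At most $2D$ jumps separate consecutive marks, so the process halts within $S=DR^3/2$ steps. All slopes lie in $[-1,1]$.

\begin{lemma}\label{lem:W}
The expected number $W$ of marks satisfies $R^3/16\le W\le R^3/8$.
\end{lemma}

\begin{proof}
Ignore halting, and consider the first $R^2/4$ calls of $\Walk(0)$. Each changes the slope by $\pm1/R$. By Kolmogorov's inequality, the slope reaches $\pm1$ with probability at most $1/4$. The number of marks has mean $R^3/4$ and variance at most $R^4/4$, so it is below $R^3/8$ with probability at most $16/R^2\le1/4$.
\end{proof}

\paragraph{The floor.}
Let $M=128DmR^3$ and $w_j=M^{-2j}$. The \emph{$j$-cells} are the intervals of length $w_j$ that tile $[0,1]$. We build functions $f_0=0,f_1,\ldots,f_S$. After step $j$, the interval $[0,1]$ is divided into \emph{$j$-pieces}. Each piece carries a history of the process, and $f_j$ is linear on it with the current slope. The only $0$-piece is $[0,1]$.

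In step $j$, cut each piece into $j$-cells. If the next step of its history is a jump, cut each cell into two pieces, with lengths proportional to the two probabilities and with the smaller slope on the left. The jump preserves the mean, so we can keep the values at the ends of the cell. If the next step is a mark, or the process has halted, each cell becomes one piece and the function is unchanged. Since $2D$ divides $M$, every $j$-piece is a union of $(j+1)$-cells.

The floor is $f=f_S$. It is $1$-Lipschitz, and it agrees with $f_j$ at the multiples of $w_{j+1}$. Hence
\begin{equation}\label{eq:err}
|f-f_j|\le w_{j+1}.
\end{equation}
The history of a uniform point of $[0,1]$ is a run of the process. Call a $j$-cell \emph{marked} if its step $j$ is a mark. The marked cells of all steps have total length $W$.

\paragraph{Families.}
Consider a marked $j$-cell. For each $k<D$, let $i_k$ be the last step before $j$ at which its history opened at depth $k$. The $i_k$-cell $V_k$ that contains it is its \emph{valley at depth $k$}. Thus $V_0\supset\cdots\supset V_{D-1}$, and steps $i_k+1,\ldots,j$ all belong to a single call $\Walk(k+1)$.

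Let $\pi_i$ be the map that reflects every $i$-cell about its midpoint. In base $M^2$ it complements all digits after the $i$th, so these maps commute. Suppose $V_k$ was opened from slope $s$. The procedure is symmetric, and the smaller slope is always placed on the left. By induction on the steps from $i_k$ to $j$, the map $\pi_{i_k}$ therefore turns each slope $s+u$ of the history into $s-u$, and leaves the sequence of instructions unchanged. So it takes our cell to a marked $j$-cell with the same $i_0,\ldots,i_{D-1}$.

The orbit of the cell under these $D$ reflections is its \emph{family}. Each family has $R$ cells, and the families partition the marked cells. Considering the coarsest reflection by which two cells differ, we get:

\begin{observation}\label{ob:family}
Two distinct cells of a family lie in opposite halves of a common valley $V_k$. One of them, and the mirror image of the other in $V_k$, lie in a common $(i_k+1)$-cell.
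\end{observation}

\paragraph{The regions.}
Divide each marked $j$-cell into $m$ equal \emph{buckets}, labeled by the vertices of the hypergraph. The \emph{tip} of a bucket is the point at height $\delta_j=w_j/(mR^2)$ above its midpoint.

Consider a family, an edge $e$, and a choice of buckets, one with each label in $e$, from distinct cells of the family. For each such choice we create a region, the convex hull of the tips of the chosen buckets. The number of regions is $n\le SM^{2S}(m+1)^R$.

\begin{lemma}\label{lem:yes}
If the hypergraph has a vertex cover of size $m/\kappa$, then $\OPT=O(D)$.
\end{lemma}

\begin{proof}
Take the floor, and a spike to every tip whose label is in the cover. This network meets every region. Its length is at most $\sqrt2+W/(\kappa R^2)=O(R/\kappa)=O(D)$.
\end{proof}

\subsection{Stage II}\label{sec:s2}

Call a $j$-cell \emph{typical} if for every $i<j$ it is at distance at least $w_i/M$ from both ends of the $i$-piece that contains it. A bucket is typical if its cell is. All atypical cells lie in a set of measure at most $4S/M$, and almost every point lies in at most $R^3/8$ marked cells. So the atypical marked cells have total length at most $SR^3/(2M)\le W/32$.

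We first show that a region rises away from the floor between its tips.

\begin{lemma}\label{lem:rise}
Let $K$ be a region defined by typical buckets in $j$-cells, and let $z=(x,y)\in K$ have height $h$. Then $h\ge\delta_j/2$. Moreover, there are a depth $k$ and a defining bucket, with midpoint $p$ and valley $V_k$, such that
\[
|x-p|\le2Dh/a_k\qquad\text{and}\qquad|V_k|\ge h/3 .
\]
\end{lemma}

\begin{proof}
We use two properties of $z$. First, it lies on or above a segment joining two defining tips, with abscissae $p\le x\le p'$. Second, $h\le3|V_0|$, since all defining tips lie over $V_0$ and $f$ is $1$-Lipschitz. If $p=p'$, take $k=0$.

Otherwise, let $V_k$ be the valley given by Observation \ref{ob:family}, opened at step $i$ from slope $s$. By symmetry, assume that $x$ is in its left half. The function $f_i(u)-su$ is symmetric in $V_k$. By the observation and (\ref{eq:err}), the values of $f(u)-su$ at $p$ and $p'$ differ by at most $3w_{i+1}$. Typicality gives $p'-p\ge2w_i/M$. So the segment has slope at least $s-2/M$.

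Let $l$ be the least index in $[i,j]$ with $x-p>w_l/M$, or $l=j$ if there is none. We claim that $f_l$ has slopes at most $s-a_k/D$ on $[p,x]$. If $l=i$, the slope is $s-a_k$. If $l>i$, then $x-p\le w_{l-1}/M$, so by typicality $[p,x]$ lies in one $(l-1)$-piece. Step $l$ of this piece belongs to the call $\Walk(k+1)$ that follows the opening of $V_k$, and Observation \ref{ob:gap} proves the claim.

The choice of $l$ gives $w_{l+1}\le(x-p)/M+w_{j+1}$. Hence, by (\ref{eq:err}),
\[
f(x)-f(p)\le(s-a_k/D+2/M)(x-p)+2w_{j+1}.
\]
Comparing with the segment, and using (\ref{eq:ak}) and the value of $M$,
\[
h\ \ge\ \delta_j-2w_{j+1}+\Big(\frac{a_k}D-\frac4M\Big)(x-p)\ \ge\ \frac{\delta_j}2+\frac{a_k}{2D}(x-p).
\]
If $|V_k|\ge h/3$ we are done. If not, then $x-p<h/3$, and depth $0$ satisfies both conditions.
\end{proof}

Let $z=(x,y)$ have height $h>0$. We say that $z$ \emph{loads} a bucket with midpoint $p$ in a $j$-cell if $\delta_j\le2h$ and, for some depth $k$,
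\[
|x-p|\le3Dh/a_k\qquad\text{and}\qquad|V_k|\ge h/12 .
\]
A deeper valley allows a wider reach, but lasts for fewer levels. The next lemma shows that the two effects cancel.

\begin{lemma}\label{lem:load}
The buckets loaded by $z$, over all steps, have total length $O(D^2R^2h)$.
\end{lemma}

\begin{proof}
Let $j^*\ge1$ be least with $w_{j^*}<h/12$. A loaded bucket of a step $j<j^*$ has $h/12\le w_j\le2mR^2h$, which holds for at most one $j$. The buckets of this step have length $R^2\delta_j\le2R^2h$, so by (\ref{eq:ak}) they contribute $O(DR^2h)$.

Now fix $k$, and consider the buckets of steps $j\ge j^*$ that are loaded by way of depth $k$. They lie in $j^*$-cells of total length $O(Dh/a_k)$. For each such bucket, $V_k$ was opened before step $j^*$. So its mark belongs to the call $\Walk(k+1)$ that executes step $j^*$. By Observation \ref{ob:marks}, the marked cells of this call inside a given $j^*$-cell have total length at most $2^{D-k}w_{j^*}$.

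Depth $k$ thus contributes $O(Dh/a_k)\cdot2^{D-k}$, which is $O(DR^2h)$ by (\ref{eq:ak}). Summing over the $D$ depths completes the proof.
\end{proof}

\begin{lemma}\label{lem:no}
If every vertex cover has size greater than $m/8$, then $\OPT+1=\Omega(R/D^2)$.
\end{lemma}

\begin{proof}
In each region defined by typical buckets, fix a point of an optimal tour. Scan these points by nonincreasing height, and select $z$ if the disk of radius $h(z)/4$ about it misses the disks selected earlier. Let $Z$ be the selected set. If $|Z|\ge2$, the tour leaves every selected disk. Since all heights are at most $3$, in any case
\[
\sum_{z\in Z}h(z)\le4\,\OPT+3 .
\]
Each fixed point $z'$ is within $h(z)/2$ of some $z\in Z$ with $h(z')\le h(z)$. Height is $\sqrt2$-Lipschitz, so $h(z')\ge h(z)/4$. Lemma \ref{lem:rise}, applied to $z'$, shows that $z$ loads a defining bucket of the region of $z'$. Call a bucket \emph{bad} if it is atypical or is loaded by a point of $Z$. Then every region has a bad defining bucket.

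We claim that more than $1/16$ of the buckets of each family are bad. Otherwise, at most $m/8$ labels are bad in more than half of its cells. These labels do not form a cover, so some edge $e$ avoids them. Each label of $e$ has a bucket that is not bad in at least $R/2\ge|e|$ cells. Choosing distinct cells greedily gives a region with no bad defining bucket, a contradiction.

The loaded buckets therefore have total length at least $W/16-W/32=\Omega(R^3)$. By Lemma \ref{lem:load}, $\sum_{z\in Z}h(z)=\Omega(R/D^2)$.
\end{proof}

\noindent{\bf Wrapping Up.}
For $\kappa$ above an absolute constant, Lemmas \ref{lem:yes} and \ref{lem:no} give a gap of $\Omega(R/D^3)$ between unsatisfiable and satisfiable formulas. We have $\log M=O(D\log N)$, and so $\log n=O(R^3D^2\log N)$. By repeating regions we may assume that $\log n=\Theta(R^3D^2\log N)$. The instance is built in time $n^{O(1)}2^{\kappa^{O(1)}}$. We make three choices of $\kappa$.
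\begin{itemize}\itemsep0pt
\item For constant $\kappa$, the time is polynomial and the gap is an arbitrarily large constant.
\item For $\kappa=\lceil\log^CN\rceil$, the time is quasi-polynomial and $\log n=R^{3+1/C+o(1)}$. For large $C$ the gap exceeds $(\log n)^{1/3-\eps}$.
\item For $\kappa=\lceil N^\gamma\rceil$ with a small constant $\gamma>0$, we have $D=\Theta(\log N)=\Theta(\log\log n)$. The gap is $\Omega((\log n)^{1/3}/D^4)$. The time is $2^{N^{O(\gamma)}}$, which is subexponential in the number of variables of the formula.
\end{itemize}
The Exponential Time Hypothesis (ETH) implies that 3SAT on $v$ variables cannot be solved in time $2^{o(v)}$. We have thus proved:

\begin{theorem}\label{thm:hard}
Consider polynomial-time approximation algorithms for TSPN with $n$ convex polygons in the plane.
\begin{enumerate}\itemsep0pt
\item Unless $\mathrm P=\mathrm{NP}$, none has a constant ratio.
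\item Unless $\mathrm{NP}$ has quasi-polynomial time algorithms, none has ratio $(\log n)^{1/3-\eps}$ for a fixed $\eps>0$.
\item Under ETH, none has ratio $c_0(\log n)^{1/3}/(\log\log n)^4$ for all large $n$, where $c_0>0$ is an absolute constant.
\end{enumerate}
\end{theorem}

\section{Applications}\label{sec:apps}

A polygon with at most $k$ vertices has at most $k$ sides in the sense of Section \ref{sec:few}. For such polygons we may skip Section \ref{sec:many} and apply Lemma \ref{lem:round} directly. For segments this improves the ratio of \cite{MM95} exponentially.

\begin{corollary}
TSPN for $n$ convex polygons with at most $k$ vertices each has a deterministic polynomial-time $O(k\log\log n)$-approximation. In particular, segments of arbitrary lengths and directions admit ratio $O(\log\log n)$.
\end{corollary}

\noindent{\bf Remark.} We do not know whether segments admit a constant ratio. The polygons of Section \ref{sec:hard} need more vertices as the gap grows.

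\medskip
Constant ratios are known for disjoint fat convex regions \cite{BGK05} and for overlapping disks \cite{DT17}. Neither result extends to overlapping fat convex regions, unless $\mathrm P=\mathrm{NP}$.

\begin{corollary}
Theorem \ref{thm:hard} holds even if every region $K$ contains a disk of diameter $d_K/4$.
\end{corollary}

\begin{proof}
Replace each region $K$, of horizontal width $\omega$, by $K+\{0\}\times[0,\omega]$. Segments between its tips have slopes in $[-1,1]$. So the new region has diameter at most $\sqrt5\,\omega$, and it contains a disk of diameter $\omega/\sqrt2$. Lemma \ref{lem:yes} still holds, as do the two properties of $z$ used in Lemma \ref{lem:rise}.
\end{proof}

Finally, a shortest tree meeting all regions is within a factor $2$ of a shortest tour, and all $\ell_p$ norms in the plane agree up to a factor $2$.

\begin{corollary}
Theorems \ref{thm:alg} and \ref{thm:hard} also hold for the Steiner tree problem with convex neighborhoods, and for both problems in every $\ell_p$ plane, $1\le p\le\infty$.
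\end{corollary}

\end{document}
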